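\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\ch}{ch}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\title[Rationality and torus orbifolds for K3 surfaces]
{Rationality, torus orbifolds\\ and complex multiplication for K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that, apart from finitely many partition functions, every rational
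N=(4,4) superconformal field theory of K3 type is an orbifold of a rational
toroidal theory by one of seven finite groups. It follows that every such
theory has a holomorphic field of bounded weight outside the N=4 algebra.
Under the usual assumptions on the moduli space of K3 sigma models, the rational
points are therefore nowhere dense, contrary to a conjecture of Gukov and Vafa.
\end{abstract}
\maketitle

\section{Introduction and results}
Gukov and Vafa \cite{GV} proposed that the sigma model on a Calabi-Yau variety
is a rational conformal field theory (CFT) precisely when the variety and its
mirror have complex multiplication (CM) in a compatible way. Their motivation
was the older question whether rational theories are dense among all CFTs.

For tori the situation is well understood. A toroidal theory is rational if and
only if its metric and B-field are rational \cite{W0,Chen}, so the rational
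points are dense. Chen \cite{Chen} proved that rationality forces an abelian
variety and its mirror to be isogenous and of CM-type, and that the converse
fails. Refined criteria for tori are studied in \cite{KOW}.

The next case is that of K3 surfaces. The points with CM are dense in the
80-dimensional moduli space of K3 theories, and Gukov and Vafa were led to
expect that the rational theories are dense as well. Benjamin, Keller, Ooguri
and Zadeh \cite{BKOZ} tested this by perturbing away from the Kummer locus. They
found some evidence that points of enhanced symmetry are dense, but reached no
conclusion. Angius, Giaccari and Volpato \cite{AGV} used the lattice of D-brane
charges to argue that the dimensions of topological defects in K3 theories have
degree at most 6 over $\Q$. They conjectured that a continuum of defects occurs
only for generalized torus orbifolds. The relation of defects to CM is discussed
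in \cite{AV}. The basic question has remained open:

\smallskip
\begin{center}
\begin{tabular}{p{10cm}r}
\textit{Which K3 theories are rational? Are they dense, as complex
multiplication predicts?}&\qquad(Q)
\end{tabular}
\end{center}
\smallskip

The first half of (Q) can be posed without constructing any sigma model. The
holomorphic fields of a rational K3 theory form a vertex operator superalgebra
of central charge 6 with an N=4 structure and a strongly rational even part. We
call this a \textit{rational N=4 algebra} (Definition \ref{Def:N4}). The
simplest rational N=4 algebras are the \textit{toroidal} ones $F\otimes V_L$,
where $F$ is generated by four free fermions and $L$ is an even positive
definite lattice of rank 4. Our main result is the following.

\smallskip\noindent
\textbf{Theorem \ref{Thm:Chiral}.}
\textit{There is a finite list with the following property. Every rational N=4
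algebra is toroidal, or is the algebra of invariants of a toroidal one under one
of seven finite subgroups of $SL_2(\C)$, or has its modular category and all its
characters on the list.}

\smallskip\noindent
The groups are $\Z_2,\Z_3,\Z_4,\Z_6$, the binary dihedral groups of order 8 and
12, and the binary tetrahedral group. They are the groups which occur in the
known orbifold constructions of K3 \cite{W1}. The shape of the theorem resembles
the classification at central charge one \cite{GR}: free fields, their
orbifolds, and finitely many exceptions. Joining left and right movers we obtain

\smallskip\noindent
\textbf{Theorem \ref{Thm:Full}.}
\textit{Apart from finitely many partition functions, every rational K3 theory is
an orbifold of a rational toroidal theory by one of these seven groups.}

\smallskip
Rational tori can approach an irrational torus because the weights of their
additional holomorphic fields tend to infinity. This cannot happen above the N=4
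algebra:

\smallskip\noindent
\textbf{Corollary \ref{Cor:Gap}.}
\textit{There is a constant $h_0$ such that every rational N=4 algebra contains a
vector of weight at most $h_0$ outside its N=4 subalgebra.}

\smallskip
These three statements are unconditional. The second half of (Q) also involves
irrational theories, and about these we make two standard assumptions, which we
do not prove. The number of holomorphic fields of each weight should be upper
semicontinuous, and a generic theory should have no holomorphic fields beyond
the N=4 algebra. Then \textit{the rational theories are nowhere dense}
(Corollary \ref{Cor:Density}), and complex multiplication of a K3 surface and
its mirror does not imply rationality. Our finiteness statements concern
categories and characters. We neither compute the finite list nor bound the
number of isomorphism classes of algebras with given characters.

The proof rests on the Witten indices of the Ramond modules. They form an
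$SL_2(\Z)$-invariant integer vector of square length 24 whose vacuum entry is 2.
Theorem \ref{Thm:Cat} says that a modular category with such a vector, and with
twists of sufficiently large order, contains the representation category of a
finite group which exhibits the algebra as a torus orbifold. If the global
dimension is an integer, this follows from an argument with unit fractions, as
in Landau's bound for the order of a group with a given class number. Most of
the work goes into proving that it is an integer. There we use Frobenius-Schur
indicators, in the spirit of \cite{BF} and \cite{Os}, to produce six almost
orthogonal translates of the vacuum. Since $6\cdot2^2=24$, they almost saturate
Bessel's inequality, and this forces the vacuum to be Galois invariant.

Section \ref{Sect:Index} constructs the index vector and identifies the algebras
which contain free fermions. Section \ref{Sect:Cat} proves the theorem on
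modular categories. Section \ref{Sect:Main} returns to vertex algebras and
answers (Q). Two lemmas on representations of $SL_2(\Z/N)$ are proved in the
Appendix.

\section{Rational N=4 algebras and their Witten indices}\label{Sect:Index}
We begin by fixing the class of algebras. A vertex operator algebra is
\textit{strongly rational} if it is simple, of CFT type, self-contragredient,
$C_2$-cofinite and rational. It is \textit{positive} if all its irreducible
modules, other than the algebra itself, have positive lowest weight, as is the
case in a unitary CFT. The modules of a positive strongly rational algebra form
a modular category with positive dimensions, and the characters transform under
$\tau\mapsto-1/\tau$ by its unitary $S$-matrix \cite{Zhu,Hu,DLN}. A tensor
factor of such an algebra is again positive and strongly rational.

The small N=4 algebra at central charge 6 is strongly generated by the Virasoro
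field, by $\mathfrak{sl}_2$-currents $J,J^{\pm}$ of level one, and by four
supercurrents. We normalize $J_0$ to have eigenvalues $\pm1$ on the doublet, and
we fix a supercurrent $G$ which generates an N=1 structure.

\begin{definition}\label{Def:N4}
A \textup{rational N=4 algebra} is a simple vertex operator superalgebra
$V=V^{ev}\oplus V^{odd}$ of central charge 6, with weights in $\Z_{\geq0}$ on
$V^{ev}$ and in $\frac12+\Z_{\geq0}$ on $V^{odd}$, such that
\begin{itemize}
\item[(i)] its conformal structure is extended to a small N=4 structure,
\item[(ii)] its parity operator is $(-1)^{J_0}$,
\item[(iii)] $V^{ev}$ is positive and strongly rational.
\end{itemize}
It is \textup{toroidal} if $V=F\otimes V_L$, where $F$ is generated by four free
fermions and contains $J,J^\pm$, the lattice $L$ is even and positive definite
of rank 4, and $G_{-1/2}$ maps $F_{1/2}$ onto $L\otimes\C$.
\end{definition}
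Conditions (i) and (ii) hold for the holomorphic fields of every K3 theory in the
sense of \cite{NW,W2}.

Let $V$ be a rational N=4 algebra. By \cite{DM2} the currents generate the simple
affine algebra $\cA^0$ of $\mathfrak{sl}_2$ at level one. This has two
irreducible modules $\cA^0,\cA^1$, of lowest weights $0,\frac14$, on which $J_0$
is even and odd respectively. Their characters are
\[
\chi_0=q^{-1/24}(1+O(q)),\qquad \chi_1=q^{5/24}(2+O(q)).
\]
By (ii) we can write
\[
V^{ev}=\cA^0\otimes U,\qquad V^{odd}=\cA^1\otimes U',
\]
where $U$ is positive and strongly rational of central charge 5. The module
$V^{odd}$ is a simple current of order two \cite{DNR}, hence so is $U'$. The
twist of $U'$ is $i$, so its monodromy with itself is $-1$. Thus $U$ and $U'$
span a modular subcategory with $S$-matrix
$\frac1{\sqrt2}\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$,
which is also the $S$-matrix of $\cA^0$. By M\"uger's theorem \cite{Mu},
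$\Rep(U)$ is the product of this subcategory and its centralizer $\cC$, and
$\cC$ is modular. We call $\cC$ \textit{the modular category of} $V$.

Let $U^{j,0}$ be the simple objects of $\cC$, with $U^{0,0}=U$, and put
$U^{j,1}=U'\boxtimes U^{j,0}$. Let $S$ be the unitary $S$-matrix of $\cC$ and $T$
the diagonal matrix of its twists $\theta_j$. The characters $\alpha_j,\beta_j$
of $U^{j,0},U^{j,1}$ satisfy
\begin{equation}\label{Eq:Transf}
\alpha_j(-1/\tau)=\sum_kS_{jk}\frac{\alpha_k+\beta_k}{\sqrt2}(\tau),\qquad
\beta_j(-1/\tau)=\sum_kS_{jk}\frac{\alpha_k-\beta_k}{\sqrt2}(\tau).
\end{equation}
Induction from $V^{ev}$ (see \cite{CKM,DNR}) gives the Neveu-Schwarz and Ramond
modules
\[
V^j=\cA^0\otimes U^{j,0}\oplus\cA^1\otimes U^{j,1},\qquad
R^j=\cA^1\otimes U^{j,0}\oplus\cA^0\otimes U^{j,1}.
\]
Put
\[
n_j:=\dim U^{j,1}_{1/4},\qquad w_j:=2\delta_{j0}-n_j .
\]
Note that $\dim V_{1/2}=2n_0$.

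\begin{lemma}\label{Lem:Index}
\begin{itemize}
\item[(i)] $Sw=-w$ and $Tw=w$.
\item[(ii)] Every vector $u$ with $Su=-u$ and $Tu=u$ satisfies
$10u_0+\sum_ju_jn_j=0$.
\item[(iii)] If $V_{1/2}=0$, then $\sum_jn_j^2=20$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The operator $G_0$ interchanges the two summands of $R^j$, and
$G_0^2=L_0-\frac14$. So the summands have equal dimensions in every weight other
than $\frac14$. By positivity, their dimensions in weight $\frac14$ are
$2\delta_{j0}$ and $n_j$. Hence
\[
\chi_1\alpha_j-\chi_0\beta_j=w_j .
\]
By (\ref{Eq:Transf}) the left hand side transforms under $\tau\mapsto-1/\tau$ by
the matrix $-S$, so $Sw=-w$. The twist of $U^{j,1}$ is $i\theta_j$, so $n_j\neq0$
implies $\theta_j=1$.

(ii) Let $\partial=q\,d/dq$ and
$F_j=\alpha_j\partial\chi_1-\beta_j\partial\chi_0$. The same calculation gives
$F_j(-1/\tau)=-\tau^2\sum_kS_{jk}F_k(\tau)$. If $\theta_j=1$, then
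$\alpha_j\in q^{-5/24}(\delta_{j0}+q\C[[q]])$ and
$\beta_j\in q^{1/24}(n_j+q\C[[q]])$, so $F_j$ is a power series in $q$ with
constant term $(10\delta_{j0}+n_j)/24$. Thus $\sum_ju_jF_j$ is a holomorphic
modular form of weight 2 for $SL_2(\Z)$, and it vanishes.

(iii) Take $u=w$.
\end{proof}

\begin{remark}
\textup{In the model of \cite{GTVW} one has $V^{ev}=(\cA^0)^{\otimes6}$ and
$V^{odd}=(\cA^1)^{\otimes6}$. The category $\cC$ has 16 invertible objects, five
of which have $n_j=2$. The vacuum row of $Sw=-w$ reads $(2-10)/4=-2$.}
\end{remark}

The next proposition is a precise form of the familiar fact that free fermions
signal a torus.

\begin{proposition}\label{Prop:Torus}
A rational N=4 algebra with $V_{1/2}\neq0$ is toroidal.
\end{proposition}
\begin{proof}
The form $a_{(0)}b=(a,b)\mathbf 1$ on $V_{1/2}=\C^2\otimes U'_{1/4}$ is symmetric
and $\mathfrak{sl}_2$-invariant. It is non-degenerate, because $V$ is simple and
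$L_1V_1=0$. Hence $U'_{1/4}$ is symplectic and $n_0\geq2$. Now all $w_j$ are
$\leq0$, while $\sum_jS_{0j}w_j=-w_0\geq0$ and $S_{0j}>0$. It follows that $w=0$
and $\dim V_{1/2}=4$.

Free fermions split off as a tensor factor \cite{GS}, so $V=F\otimes W$ with $F$
generated by $V_{1/2}$. The product of two independent fermions of charge $\pm1$
is a non-zero vector of weight 1 and charge $\pm2$ in $\cA^0\otimes U$, hence a
multiple of $J^\pm$. So the currents lie in $F$. Then $J_0$ vanishes on $W$, and
$W$ is even. It is positive and strongly rational of central charge 4.

For $a\in V_{1/2}$ put $\hat a=G_{-1/2}a$, and note that
$G_{1/2}a=[L_1,G_{-1/2}]a=0$. Put $[a,b]=\hat a_{(0)}b$. The operator $G_{-1/2}$
is an odd derivation with square $L_{-1}$. Applying it to $\hat a_{(0)}b$ and to
$\hat a_{(1)}b=0$ gives
\[
\hat a_{(0)}\hat b=\widehat{[a,b]},\qquad \hat a_{(1)}\hat b=(a,b)\mathbf 1 .
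\]
Thus the $\hat a$ form a four-dimensional Lie subalgebra $\mathfrak g\subset V_1$
on which the invariant form is non-degenerate, and the fields $a,\hat a$ satisfy
the relations of the supercurrent algebra of $\mathfrak g$.

Suppose that $\mathfrak g$ is not solvable. Then
$\mathfrak g=\mathfrak{sl}_2\oplus\C$, with $\mathfrak{sl}_2$ at some level
$k\neq0$. The Kac-Todorov construction \cite{KT} gives an N=1 supercurrent $G'$
of central charge $6-6/k$ with $G'_{-1/2}a=\hat a$ and $G'_{1/2}a=0$. The odd
vector $G-G'$ commutes with $F$, so it lies in $W$ and is zero. This contradicts
$c=6$.

Hence $\mathfrak g$ is solvable. By \cite{DM1} the Lie algebra $V_1$ is
reductive. The derived algebra of a Borel subalgebra is orthogonal to that Borel
subalgebra, so $[\mathfrak g,\mathfrak g]\perp\mathfrak g$. Thus $\mathfrak g$ is
abelian, and lies in $W_1$. A nilpotent element of a reductive Lie algebra is
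orthogonal to its centralizer, so $\mathfrak g$ contains no non-zero nilpotent
element. The semisimple parts of its elements therefore form a toral subalgebra
of $W_1$ of dimension 4. By \cite{DM1}, the rank of $W_1$ is at most the central
charge 4, and equality implies that $W$ is a lattice algebra. So this toral
subalgebra is a Cartan subalgebra. It commutes with $\mathfrak g$, hence equals
$\mathfrak g$, and $W=V_L$ with $L\otimes\C=\mathfrak g$.
\end{proof}

\section{Modular categories of K3-type}\label{Sect:Cat}
No vertex algebras appear in this section. Let $\cC$ be a modular category whose
simple objects $j$ have positive dimensions $d_j$. We write $0$ for the unit
object, $e_j$ for the standard basis vectors, and
\[
D^2=\sum_jd_j^2,\qquad x_j=S_{0j}=d_j/D .
\]
The \textit{level} $N$ of $\cC$ is the order of $T$.

\begin{definition}
We say that $\cC$ is \textup{of K3-type} if it is equipped with an object
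$X=\bigoplus_{l\in\cB}n_l\,l$, where $0\notin\cB$, $n_l\geq1$ and
$\sum_ln_l^2=20$, such that
\[
w=2e_0-\sum_{l\in\cB}n_le_l\quad\mbox{satisfies}\quad Sw=-w,\quad Tw=w .
\]
\end{definition}
By Lemma \ref{Lem:Index}, the modular category of a rational N=4 algebra with
$V_{1/2}=0$ is of K3-type. A fusion subcategory is called \textit{Tannakian} if
it is braided equivalent to $\Rep(\Gamma)$ for a finite group $\Gamma$.

\begin{theorem}\label{Thm:Cat}
There is a constant $N_0$ such that in every modular category of K3-type of level
$N>N_0$, the object $X$ has a subobject $X_0$ of dimension 2 which generates a
Tannakian subcategory.
\end{theorem}

\subsection{Preliminaries}
Let $\cC$ be of K3-type. Put
$s=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$,
$t=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\ell=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, so that
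$s^{-1}ts=\ell^{-1}$. In any modular category $(ST)^3$ is a scalar multiple of
$S^2$, and evaluating on $w$ shows that here the scalar is $-1$. Hence
\[
\rho(s)=-S,\qquad\rho(t)=T
\]
defines a unitary representation of $SL_2(\Z)$ which fixes $w$. We shall use
three general facts.

\smallskip\noindent
(M1) \textit{Verlinde formula.} For each $m$, the numbers
$\lambda_a(m)=S_{am}/x_m$ define a character of the fusion ring. They are
algebraic integers with $|\lambda_a(m)|\leq d_a$, and
\[
N_{ab}^c=\sum_m\lambda_a(m)S_{bm}\overline{S_{cm}} .
\]
In particular $x_m^{-2}=\sum_a|\lambda_a(m)|^2$ is an algebraic integer. The
objects $a$ and $m$ centralize each other if and only if $\lambda_a(m)=d_a$
\cite{Mu}.

\smallskip\noindent
(M2) \textit{Congruence property and Galois symmetry} \cite[Thm. II]{DLN}. The
representation $\rho$ factors through $SL_2(\Z/N)$ and has entries in
$\Q(\zeta_N)$. For $u\in(\Z/N)^*$ let $\sigma_u$ be the corresponding
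automorphism of this field, and let $H_u=\rho(\mathrm{diag}(u,u^{-1}))$. Then
$H_u$ is a signed permutation matrix and $\sigma_u(S)=H_uS$. Writing
$j\mapsto u(j)$ for the permutation and $\epsilon_u(j)$ for the signs, we have
\[
\sigma_u(S_{jk})=\epsilon_u(j)S_{u(j),k}=\epsilon_u(k)S_{j,u(k)},\qquad
\theta_{u(j)}=\theta_j^{u^2}.
\]

\smallskip\noindent
(M3) \textit{Frobenius-Schur indicators} \cite{NS}. The number
\[
\nu_n(j)=\sum_{a,b}N_{ab}^j\,x_ax_b\,(\theta_a/\theta_b)^n
\]
is the trace of an operator of finite order on $\Hom(0,j^{\otimes n})$.

\smallskip
Since $H_uw=w$, the permutations $u$ preserve the set $\cB\cup\{0\}$, which has
at most 21 elements. If $u$ fixes an element $l$ of this set, then
$\epsilon_u(l)=1$. Moreover $|w_{u(0)}|=2$ and $\|w\|^2=24$, so the orbit of $0$
has at most six elements. This is the counterpart of the degree bound of
\cite{AGV}.

Let $r(j)$ be the largest prime power dividing the order of $\theta_j$, with
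$r(j)=1$ if $\theta_j=1$. For a prime power $r$ there are at least $r/8$ squares
in $(\Z/r)^*$. So the orbit of $j$ has at least $r(j)/8$ elements. Consequently,
\begin{equation}\label{Eq:Growth}
N\to\infty\quad\mbox{implies}\quad\max_jr(j)\to\infty\quad\mbox{and}\quad x_0\to0 .
\end{equation}
The proof of the following estimate is postponed to the Appendix.

\begin{lemma}\label{Lem:Mixing}
For every simple object $k$ and every root of unity $\zeta$,
\[
\sum_{j:\,\theta_j=\zeta}|S_{kj}|^2\leq4\,r(k)^{-1/3}.
\]
\end{lemma}

\subsection{The intersection form and Gauss sums}
For simple objects $a,b$ define the integer
\[
I(a,b)=\sum_{l\in\cB}n_lN_{la}^b-2\delta_{ab}.
\]
In physics this is the open string Witten index of two Cardy branes (cf.
\cite{BDLR}). As for irreducible curves on a K3 surface, we have $I(a,a)\geq-2$,
and $I(a,b)\geq0$ for $a\neq b$. Part (i) below plays the r\^ole of the Hodge
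index theorem. Put
\[
\kappa(a)=\sum_{l\in\cB}\frac{n_l}{d_l}|\lambda_l(a)|^2 .
\]

\begin{lemma}\label{Lem:Form}
\begin{itemize}
\item[(i)] We have
\[
I(a,b)=x_0d_ad_b\Bigl(2-\sum_{l\in\cB}\frac{n_l}{d_l}
\lambda_l(a)\overline{\lambda_l(b)}\Bigr).
\]
In particular $I(a,a)=x_0d_a^2(2-\kappa(a))$.
\item[(ii)] If $I(a,a)>0$ and $I(b,b)\geq0$, then $x_0d_ad_b\geq\frac14$.
\item[(iii)] If $r(k)>r_0:=8\cdot21!$, then $I(k,k)\geq0$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The equation $Sw=-w$ says that $\sum_ln_l\lambda_l(m)-2=w_m/x_m$. By (M1),
\begin{equation}\label{Eq:Form}
I(a,b)=\sum_{m\in\cB\cup\{0\}}\frac{w_m}{x_m}S_{am}\overline{S_{bm}} .
\end{equation}
Now substitute $S_{am}=x_0d_a\lambda_m(a)$.

(ii) Here $\kappa(a)<2$ and $\kappa(b)\leq2$. By (i) and the Cauchy-Schwarz
inequality, $0<I(a,b)\leq4x_0d_ad_b$. The claim follows because $I(a,b)$ is an
integer.

(iii) The elements $u$ which fix $\cB\cup\{0\}$ pointwise form a subgroup of
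index at most $21!$. The orbit of $k$ is larger than this, so one of them moves
$k$. For this $u$ and all $m\in\cB\cup\{0\}$ we have
$S_{mk}=\sigma_u(S_{mk})=\epsilon_u(k)S_{m,u(k)}$. Taking $m=0$ shows that
$\epsilon_u(k)=1$. By (\ref{Eq:Form}), $I(k,k)=I(k,u(k))\geq0$.
\end{proof}

Consider the normalized higher Gauss sums (cf. \cite{NSW})
\[
g_n=\sum_jx_j^2\theta_j^n=\rho(\ell^{-n})_{00}.
\]
They can be estimated on any row of $S$.

\begin{lemma}\label{Lem:Gauss}
Put $\mu(j,m)=|S_{jm}|/(x_0d_jd_m)$, so that $0\leq\mu(j,m)\leq1$. For every
simple object $k$,
\[
|g_2|^2\leq\sum_j\frac{|S_{kj}|^2}{d_j},\qquad
|g_3|^2\leq\sum_{j,m}|S_{kj}|^2|S_{jm}|^2\mu(j,m).
\]
\end{lemma}
\begin{proof}
Let $p_m=|(ST^nS)_{0m}|^2$, so that $p_0=|g_n|^2$. Inserting the Verlinde formula
into (M3) gives $\nu_n(j)=\sum_mp_m\overline{\lambda_j(m)}$. Since
$\lambda_j(m)/d_j=\lambda_m(j)/d_m$, a second use of the Verlinde formula gives
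\[
\sum_j|S_{kj}|^2\frac{\nu_n(j)}{d_j}=\sum_m\frac{p_m}{d_m}N_{mk}^k\geq p_0 .
\]
By (M3), $|\nu_n(j)|\leq\dim\Hom(0,j^{\otimes n})$. This dimension is at most 1
for $n=2$. For $n=3$ it equals $\sum_mS_{jm}^3/x_m$, which is at most
$d_j\sum_m|S_{jm}|^2\mu(j,m)$.
\end{proof}

From now on we argue with sequences of categories, and we suppress the index of
the sequence. After passing to a subsequence we may identify the sets $\cB$ in
such a way that the $n_l$ are constant.

\begin{proposition}\label{Prop:Gauss}
Consider a sequence of modular categories of K3-type with $N\to\infty$ and
$D^2\notin\Z$. Then $g_2\to0$ and $g_3\to0$ along a subsequence.
\end{proposition}
\begin{proof}
Let $k$ be a sequence of simple objects with $r(k)\to\infty$. Such sequences
exist by (\ref{Eq:Growth}). Choose $j$ at random with probability $|S_{kj}|^2$,
and then $m$ with probability $|S_{jm}|^2$. A bound on $r(j)$ leaves only
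finitely many values for $\theta_j$. So Lemma \ref{Lem:Mixing} shows that
$r(j)\to\infty$ in probability, and then that $r(m)\to\infty$ in probability.

We claim that along a subsequence we can choose $k$ and a constant $c_1>0$ such
that, with probability tending to one,
\begin{equation}\label{Eq:Claim}
x_0d_j^2\geq c_1\quad\mbox{and}\quad x_0d_jd_m\geq c_1 .
\end{equation}
This suffices. Indeed, (\ref{Eq:Claim}) and Lemma \ref{Lem:Mixing} give
$1/d_j\leq(x_0/c_1)^{1/2}$ and $\mu(j,m)\leq2r(j)^{-1/6}/c_1$. Thus $1/d_j$ and
$\mu(j,m)$ tend to zero in probability. They are bounded by 1, so their
expectations tend to zero, and Lemma \ref{Lem:Gauss} applies.

If there are constants $c_1>0$ and $r_1$ such that eventually $x_0d_a^2\geq c_1$
for all $a$ with $r(a)\geq r_1$, then any $k$ will do. Otherwise we can pass to a
subsequence and choose $k$ with
\[
r(k)\to\infty\quad\mbox{and}\quad x_0d_k^2\to0 .
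\]
All statements below are meant far enough along this sequence. By Lemma
\ref{Lem:Form} we have $0\leq I(k,k)\leq2x_0d_k^2$. So $I(k,k)=0$, which means
\begin{equation}\label{Eq:Null}
\kappa(k)=2,\qquad\sum_{l\in\cB}n_lN_{lk}^k=2 .
\end{equation}
For any $b$, the inequality $I(b,b)\geq-2$ gives $\kappa(b)\leq2+2/(x_0d_b^2)$.
Hence by Cauchy-Schwarz
\[
I(k,b)\leq x_0d_kd_b\bigl(2+\sqrt{2\kappa(b)}\bigr)
\leq4x_0d_kd_b+2\sqrt{x_0}\,d_k .
\]
The last term is less than $\frac12$ and $I(k,b)$ is an integer, so
$I(k,b)\leq8x_0d_kd_b$. For $l\in\cB$ and $b\neq k$ we have
$N_{lk}^b\leq I(k,b)$, and therefore
\begin{equation}\label{Eq:Square}
\sum_{b\neq k}(N_{lk}^b)^2\leq8x_0d_k\sum_bN_{lk}^bd_b=8x_0d_k^2\,d_l .
\end{equation}

We may assume that each $d_l$ is bounded or tends to infinity. Let $\cB_0$ be the
set of $l\in\cB$ of the first kind. For $l\in\cB_0$ the right hand side of
(\ref{Eq:Square}) is less than 1, so $l\otimes k$ is a multiple of $k$. Hence
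$d_l=N_{lk}^k$, and $\lambda_l(j)=d_l$ whenever $S_{kj}\neq0$. For such $j$ we
obtain
\[
\kappa(j)=\kappa_0+\kappa_1(j),\qquad
\kappa_0=\sum_{l\in\cB_0}n_ld_l,\qquad
\kappa_1(j)=\sum_{l\in\cB\setminus\cB_0}\frac{n_l}{d_l}|\lambda_l(j)|^2 .
\]
By (\ref{Eq:Null}), $\kappa_0\in\{0,1,2\}$. By (M1), the expectation of
$|\lambda_l(j)|^2$ is $\sum_b(N_{lk}^b)^2$. So by (\ref{Eq:Null}) and
(\ref{Eq:Square}), the expectation of $\kappa_1(j)$ is at most
\[
\sum_{l\in\cB\setminus\cB_0}n_l\Bigl(\frac4{d_l}+8x_0d_k^2\Bigr)\longrightarrow0 .
\]

Suppose that $\kappa_0=2$. Pick $j$ with $S_{kj}\neq0$ and $r(j)>r_0$. Then
$\kappa(j)\leq2$ by Lemma \ref{Lem:Form}, so $S_{lj}=0$ for all
$l\in\cB\setminus\cB_0$. But $S_{u(0),j}=\pm\sigma_u(x_j)\neq0$ for every $u$.
Hence $u(0)\in\cB_0\cup\{0\}$, and $d_{u(0)}$ is an integer. As
$\sigma_u(x_0)=\pm d_{u(0)}x_0$ and $\sigma_u$ has finite order, we get
$d_{u(0)}=1$. Thus the algebraic integer $D^2=x_0^{-2}$ is rational, contrary to
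assumption.

So $\kappa_0\leq1$. With probability tending to one we then have $\kappa(j)<2$
and $r(m)>r_0$, whence $I(j,j)>0$ and $I(m,m)\geq0$. Lemma \ref{Lem:Form} (ii)
gives (\ref{Eq:Claim}) with $c_1=\frac14$.
\end{proof}

\subsection{Integrality of the global dimension}
Let $E$ be the space of $T$-invariant vectors and $P$ the orthogonal projection
onto it. For a primitive vector $(a,c)\in\Z^2$, choose $\gamma\in SL_2(\Z)$ with
first column $(a,c)$, and put $[a,c]=P\rho(\gamma)|_E$. This operator depends
only on $c$ and on $a$ modulo $c$. Define
\[
M=4[0,1]+[1,2],\qquad M'=[1,3]+[2,3]-2[0,1].
\]
The matrices $H_u$ preserve $E$. For a character $\psi$ of $(\Z/N)^*$ let
$E^\psi\subset E$ be the subspace on which $H_u=\psi(u)$. The second result of
the Appendix is

\begin{lemma}\label{Lem:Neben}
The operators $M$ and $M'$ map $E^\psi$ to $E^{\bar\psi}$. There is an absolute
constant $c_2>0$ such that
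\[
\|(1+M)f\|^2+\|M'f\|^2\geq c_2\|f\|^2
\]
for all $f$ in the sum of the $E^\psi$ with $\psi$ even, non-trivial and of order
at most 6.
\end{lemma}

\begin{proposition}\label{Prop:Integral}
If the level of a modular category of K3-type is large enough, then $D^2\in\Z$.
\end{proposition}
\begin{proof}
Otherwise Proposition \ref{Prop:Gauss} gives a sequence with $D^2\notin\Z$ and
$x_0,g_2,g_3\to0$. For a primitive vector $v$ let $f_v=\rho(\gamma)e_0$, where
$\gamma$ has first column $v$. This is well defined, because $e_0$ is fixed by
$\rho(\pm t)$. We have $\|f_v\|=1$ and $\langle f_v,w\rangle=2$.

For $n=1,2,3$ the only units modulo $n$ are $\pm1$. So a matrix with lower left
entry $\pm n$ has the form $\pm t^a\ell^{\pm n}t^b$, and for $n=1$ also the form
$\pm t^ast^b$. It follows that $|\langle f_v,f_{v'}\rangle|$ equals $x_0$,
$|g_2|$ or $|g_3|$ when $|\det(v,v')|$ equals 1, 2 or 3 respectively. Any two
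distinct members of one of the sets
\begin{align*}
\Sigma&=\{(1,0),(0,1),(1,1),(-1,1),(2,1),(1,2)\},\\
\Sigma'&=\{(1,0),(0,1),(1,1),(1,2),(1,3),(2,3)\}
\end{align*}
have such a determinant. Using $\|w\|^2=24$ we find
\[
\Bigl\|\sum_{v\in\Sigma}f_v-\frac w2\Bigr\|^2=(6+o(1))-12+6\longrightarrow0,
\]
and likewise for $\Sigma'$. Applying $P$ we obtain
\[
\|(1+M)e_0-w/2\|\to0,\qquad\|(1+M+M')e_0-w/2\|\to0 .
\]

Let $n\leq6$ be the size of the orbit of $0$. The vectors $H_ue_0$ form an
orthonormal set of $n$ elements, and $H_{-1}e_0=e_0$. So the component of $e_0$
in $E^1$ has square length $1/n$. The remainder $f$ involves only even
non-trivial characters of order at most 6. Since $w\in E^1$, the limits above
give $\|(1+M)f\|\to0$ and $\|M'f\|\to0$. By Lemma \ref{Lem:Neben},
$1-1/n=\|f\|^2\to0$. Hence eventually $n=1$. Then $x_0$ is fixed by all
$\sigma_u$, and $D^2\in\Z$. This is a contradiction.
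\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Cat}]
Suppose there is a sequence of counterexamples with $N\to\infty$. Then $x_0\to0$,
and by Proposition \ref{Prop:Integral} we may assume $D^2\in\Z$. This implies
$d_j^2\in\Z$ for all $j$ \cite[Prop. 8.27]{ENO}. So the algebraic integers
$x_j^{-2}$ are positive rational integers. Passing to a subsequence, we can write
$\cB=\cB'\sqcup\cB''$, where $x_l\to0$ for $l\in\cB'$ and $x_l$ is constant for
$l\in\cB''$.

Let $b\in\cB\cup\{0\}$ have bounded dimension. Row $b$ of the equation $Sw=-w$
reads
\[
2x_0d_b-\sum_{l\in\cB'}n_lx_l\lambda_b(l)=\sum_{l\in\cB''}n_lx_l\lambda_b(l)-w_b .
\]
The left hand side tends to zero. The conjugates of the algebraic integer
$\lambda_b(l)$ are the numbers $\lambda_b(u(l))$. There are at most 21 of them,
and they are bounded by $d_b$. So $\lambda_b(l)$ ranges over a finite set, and so
does the right hand side. Hence both sides vanish eventually. Dividing by $x_0$,
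\begin{equation}\label{Eq:Landau}
\sum_{l\in\cB'}n_ld_l\lambda_b(l)=2d_b .
\end{equation}
For $b=0$ this says that $X_0=\bigoplus_{l\in\cB'}n_l\,l$ has dimension 2. In
particular (\ref{Eq:Landau}) applies to every $b\in\cB'$. As
$|\lambda_b(l)|\leq d_b$, it forces $\lambda_b(l)=d_b$ for all $b,l\in\cB'$. By
(M1), $X_0$ centralizes itself. The subcategory it generates is therefore
symmetric. Its dimensions are positive, and its twist is trivial because the
twist of $X_0$ is. By Deligne's theorem \cite{De} it is Tannakian, a
contradiction.
\end{proof}

\section{Rational K3 theories, torus orbifolds and complex multiplication}
\label{Sect:Main}
In Section \ref{Subsect:Chiral} we treat the algebras of bounded level and combine
the result with Theorem \ref{Thm:Cat}. Section \ref{Subsect:Full} passes to
theories with both chiralities, and Section \ref{Subsect:Density} deals with the
density question.

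\subsection{Classification of rational N=4 algebras}\label{Subsect:Chiral}
The first step is a modular bootstrap estimate at $\tau=i$, in the manner of
\cite{He}.

\begin{proposition}\label{Prop:Bounded}
Fix $N$. The rational N=4 algebras whose modular category has level $N$ give rise
to only finitely many modular categories and finitely many systems of characters
$(\alpha_j,\beta_j)_j$.
\end{proposition}
\begin{proof}
By (\ref{Eq:Transf}) and positivity,
\begin{equation}\label{Eq:Cardy}
e^{-5\pi/(12y)}\alpha_0(iy)=\frac{x_0}{\sqrt2}+\sum_{h>0}m_he^{-2\pi h/y},
\qquad m_h\geq0 .
\end{equation}
This is a non-decreasing function of $y$. Write $\alpha_0(iy)=e^{5\pi y/12}Z(y)$,
where $Z(y)=\sum_n\dim U_n\,e^{-2\pi ny}$. The logarithmic derivative of
(\ref{Eq:Cardy}) at $y=1$ is non-negative, so
\[
Z(1)-1\leq\sum_nn\dim U_n\,e^{-2\pi n}\leq\tfrac5{12}Z(1).
\]
Hence $Z(1)\leq12/7$, and each $\dim U_n$ is bounded independently of $V$.

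The order of $e^{2\pi i(L_0-5/24)}$ on the irreducible $U$-modules divides $24N$.
By \cite{DLN}, their characters are invariant under $\Gamma(24N)$. All weights
are non-negative, so $\eta^{24}\alpha_j$ and $\eta^{24}\beta_j$ are holomorphic
modular forms of weight 12 for this group. Such a form is determined by a number
of Fourier coefficients which depends only on $N$. Thus there are finitely many
possibilities for $\alpha_0$. By (\ref{Eq:Cardy}), $\alpha_0$ determines $x_0$.
So $D$ is bounded, and with it the number of simple objects. There are only
finitely many modular categories with a given number of simple objects
\cite{BNRW}. Finally (\ref{Eq:Transf}) gives
$\alpha_j(i)+\beta_j(i)\leq\sqrt2D\alpha_0(i)$, which bounds each coefficient of
each character.
\end{proof}

\begin{theorem}\label{Thm:Chiral}
There is a finite list of modular categories and systems of characters such that
every rational N=4 algebra $V$ satisfies at least one of the following:
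\begin{itemize}
\item[(a)] $V$ is toroidal.
\item[(b)] $V=\widetilde V^\Gamma$, where $\widetilde V$ is toroidal and $\Gamma$
is a group of automorphisms fixing the N=4 generators. The group $\Gamma$ is
cyclic of order 2, 3, 4 or 6, binary dihedral of order 8 or 12, or binary
tetrahedral.
\item[(c)] The modular category and the characters of $V$ are on the list.
\end{itemize}
\end{theorem}
\begin{proof}
If $V_{1/2}\neq0$, then (a) holds by Proposition \ref{Prop:Torus}. Otherwise
$\cC$ is of K3-type. Proposition \ref{Prop:Bounded} provides the list for the
levels $N\leq N_0$. Let $N>N_0$, and let $\Rep(\Gamma)\subset\cC$ be the
subcategory generated by the object $X_0$ of Theorem \ref{Thm:Cat}. Then $X_0$ is
a faithful two-dimensional representation of $\Gamma$, and $\Gamma\neq1$ because
$0\notin\cB$.

The functions on $\Gamma$ form a connected commutative separable algebra
$\mathcal O(\Gamma)$ in $\cC$ with trivial twist. By \cite{HKL} it is a simple
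vertex operator algebra $\widetilde U$ of CFT type, on which $\Gamma$ acts with
$\widetilde U^\Gamma=U$. It is again positive and strongly rational
\cite{HKL,McR}. Since $\mathcal O(\Gamma)$ centralizes $U'$, the product of
algebras
\[
\widetilde V=V\boxtimes_{V^{ev}}(\cA^0\otimes\widetilde U)
=\bigoplus_{j\in\mathrm{Irr}\,\Gamma}V^j\otimes j^*
\]
is a commutative superalgebra in $\Rep(V^{ev})$, that is, a vertex operator
superalgebra extending $V$ \cite{CKM}. Here $\Gamma$ acts on the multiplicity
spaces $j^*$, and $\widetilde V^\Gamma=V$. The even part
$\cA^0\otimes\widetilde U$ is simple, and the odd part is an invertible module
over it with non-zero square. So $\widetilde V$ is simple, and it is a rational
N=4 algebra.

We have $\widetilde V_{1/2}=\C^2\otimes Y$, where the $\Gamma$-module
$Y=\bigoplus_jU^{j,1}_{1/4}\otimes j^*$ contains $X_0^*$. By Proposition
\ref{Prop:Torus} and its proof, $\widetilde V=F\otimes V_L$ is toroidal and $Y$
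is a symplectic plane. Hence $Y=X_0^*$ and $\Gamma\subset SL(Y)$. The map
$G_{-1/2}$ identifies $L\otimes\C$ with $Y\oplus Y$ as a $\Gamma$-module, and
$\Gamma$ preserves $L$, which is the set of weights of $L\otimes\C$ on $V_L$. So
the traces of $\Gamma$ on $Y$ are rational, and every element has order
$1,2,3,4$ or $6$. The non-trivial finite subgroups of $SL_2(\C)$ with this
property are those in (b).
\end{proof}

\subsection{Rational K3 theories}\label{Subsect:Full}
According to Moore and Seiberg \cite{MS}, a rational CFT is described by its
maximal left and right chiral algebras together with an equivalence of their
representation categories. We take this description as the definition. The
condition on weight $\frac12$ below excludes the tori, whose Witten indices
vanish.

\begin{definition}
A \textup{rational K3 theory} consists of two rational N=4 algebras $V,\bar V$
with $V_{1/2}=\bar V_{1/2}=0$ and a ribbon equivalence $\cC\simeq\bar\cC$ of
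their modular categories. We use the equivalence to identify the simple objects.
The Neveu-Schwarz space of states is
\[
\mathcal H=\bigoplus_jV^j\otimes\bar V^{j^*}.
\]
\end{definition}

The same construction applied to two toroidal algebras gives a \textit{rational
toroidal theory}. Indeed, the modular category of $F\otimes V_L$ is $\Rep(V_L)$.
An equivalence $\Rep(V_L)\simeq\Rep(V_{\bar L})$ gives an isometry of
discriminant forms, which glues $L$ and $\bar L(-1)$ to an even unimodular
lattice of signature $(4,4)$. The resulting space of states is that of the
lattice vertex algebra of \cite[\S5]{Chen} for a real four-torus with rational
metric and B-field.

\begin{theorem}\label{Thm:Full}
Apart from finitely many partition functions, every rational K3 theory is an
orbifold of a rational toroidal theory $\widetilde{\mathcal H}$ by one of the
seven groups $\Gamma$ of Theorem \ref{Thm:Chiral}. More precisely, $\Gamma$ acts
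on $\widetilde{\mathcal H}$ and fixes both N=4 algebras, $V$ and $\bar V$ are the
invariants of its two chiral algebras, and $\widetilde{\mathcal H}^\Gamma$ is the
untwisted sector of $\mathcal H$, that is, the sum over those $j$ which
centralize $\Rep(\Gamma)$.
\end{theorem}
\begin{proof}
The levels $N\leq N_0$ give finitely many partition functions by Proposition
\ref{Prop:Bounded}. Let $N>N_0$. Apply Lemma \ref{Lem:Index} (ii) for $V$ to the
index vector $\bar w$ of $\bar V$. This gives $\sum_jn_j\bar n_j=20$, so
$\sum_j(n_j-\bar n_j)^2=0$. Thus the two sides define the same object $X$, and we
can extend both by the same algebra $\mathcal O(\Gamma)$.

By the proof of Theorem \ref{Thm:Chiral}, both extensions are toroidal. Both have
as modular category the category $\widetilde\cC$ of local
$\mathcal O(\Gamma)$-modules in $\cC$ \cite{HKL,CKM}, with the same action of
$\Gamma$. So they define a rational toroidal theory $\widetilde{\mathcal H}$ on
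which $\Gamma$ acts diagonally. The $\Gamma$-equivariant objects of
$\widetilde\cC$ form the centralizer of $\Rep(\Gamma)$ in $\cC$ \cite{DGNO}. Only
objects $j,k$ of this centralizer occur in $\widetilde{\mathcal H}$, and the
multiplicity space of $V^j\otimes\bar V^{k^*}$ is $\Hom_{\widetilde\cC}(j,k)$.
Its space of $\Gamma$-invariants is $\Hom_\cC(j,k)$, which proves the last
assertion.
\end{proof}

\subsection{Density and complex multiplication}\label{Subsect:Density}
The classification has the following consequence, in which orbifolds no longer
appear.

\begin{corollary}\label{Cor:Gap}
There is a constant $h_0$ such that every rational N=4 algebra contains a vector
of weight at most $h_0$ outside the subalgebra generated by its N=4 generators.
\end{corollary}
\begin{proof}
In the cases (a) and (b) of Theorem \ref{Thm:Chiral}, take the conformal vector
$\omega_L$ of $V_L$. It is invariant under $\Gamma$ and $\mathfrak{sl}_2$. The
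$\mathfrak{sl}_2$-invariant vectors of weight 2 in the N=4 subalgebra are spanned
by $\omega_F+\omega_L$ and the conformal vector of $\cA^0\subset F$. The latter
is not a multiple of $\omega_F$, since the central charges are 1 and 2. So
$\omega_L$ is not in their span.

For case (c), note that the N=4 subalgebra is strongly generated by four even and
four odd fields. Its character is therefore bounded coefficientwise by
\[
q^{-1/4}\prod_{n\geq1}\frac{(1+q^{n-1/2})^4}{(1-q^n)^4}=\frac{\vartheta_3^2}{\eta^6}.
\]
At $\tau=iy$ this is asymptotic to $y^2e^{\pi/(2y)}$ as $y\to0$. By
(\ref{Eq:Transf}), the character $\ch V=\chi_0\alpha_0+\chi_1\beta_0$ is
asymptotic to $x_0e^{\pi/(2y)}$. So some coefficient of $\ch V$ exceeds the
bound. The first weight at which this happens depends only on $\ch V$, for which
there are finitely many possibilities.
\end{proof}

We can now settle the second half of (Q).

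\begin{corollary}\label{Cor:Density}
Let $\mathcal M$ be a topological space. For each $m\in\mathcal M$ let $V(m)$ be
a vertex operator superalgebra with a small N=4 structure of central charge 6.
Assume that
\begin{itemize}
\item[(H1)] $m\mapsto\dim V(m)_h$ is upper semicontinuous for every $h$,
\item[(H2)] the points at which $V(m)$ is the simple N=4 algebra are dense.
\end{itemize}
Then the points at which $V(m)$ is a rational N=4 algebra are nowhere dense.
\end{corollary}
\begin{proof}
The simple N=4 algebra is a subquotient of every $V(m)$. Consider the set of $m$
for which the two have equal dimensions in all weights $h\leq h_0$. This set is
open by (H1) and dense by (H2). By Corollary \ref{Cor:Gap} it contains no
rational point.
\end{proof}

\begin{remark}
\textup{Let $\mathcal M$ be the moduli space of K3 sigma models \cite{NW}, and let
$V(m)$ consist of the holomorphic fields. Then (H1) holds if the spectrum is
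discrete and varies continuously. Hypothesis (H2) is the usual description of the
generic chiral algebra \cite{W2,BKOZ}. It is supported by perturbation theory
\cite{KZ}, and its analogue for the chiral de Rham complex is a theorem of Song
\cite{So}. A point of $\mathcal M$ is given by a positive four-plane in
$H^*(K3,\mathbb R)$. Consider the four-planes which are orthogonal sums of two
rational planes with the same discriminant modulo squares. For these the K3
surface and its mirror have CM by the same imaginary quadratic field. They form a
non-empty set stable under $SO(4,20;\Q)$, hence a dense set. Under (H1) and (H2),
an open dense subset of $\mathcal M$ therefore contains a dense set of such CM
points and no rational theory at all.}
\end{remark}

\section{Appendix: Two lemmas on representations of $SL_2(\Z/N)$}
The arguments below apply to any finite-dimensional unitary representation $\rho$
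of $SL_2(\Z/N)$. The first one uses the familiar principle that convolution is
small on an irreducible representation of large dimension (cf. \cite{Go}).

\begin{proof}[Proof of Lemma \ref{Lem:Mixing}]
We may assume $r=r(k)=p^a>1$. Let $P_1$ be the projection onto the
$\theta_k$-eigenspace of $\rho(t)$. Since $s^{-1}ts=\ell^{-1}$, it suffices to
show that $\|P_1P_2P_1\|\leq4r^{-1/3}$ for every eigenprojection $P_2$ of
$\rho(\ell)$.

Let $p^n$ be the exact power of $p$ in $N$. The components of $t$ and $\ell$ in
the factor $K=SL_2(\Z/p^n)$ are powers of $t$ and $\ell$. Replacing $t$ and
$\ell$ by these components only enlarges the two eigenspaces. So we may assume
that $N=p^n$, that the eigenvalue $\zeta_1$ belonging to $P_1$ has order $r$, and
that $\rho$ is irreducible with $P_1\neq0$. Conjugation by diagonal matrices
shows that all $\zeta_1^{u^2}$ are eigenvalues of $\rho(t)$. Hence
$\dim\rho\geq r/8$.

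Let $\zeta_2$ be the eigenvalue belonging to $P_2$. Then
\[
P_1P_2P_1=N^{-3}\sum_{x,y,z\in\Z/N}\zeta_1^{-x-z}\zeta_2^{-y}\rho(t^x\ell^yt^z).
\]
Put $e=\lceil a/3\rceil$. The terms with $p^e\mid y$ contribute an operator of
norm at most $p^{-e}\leq r^{-1/3}$. Write the sum of the other terms as
$\rho(h)=\sum_{g\in K}h(g)\rho(g)$. The matrix $t^x\ell^yt^z$ has first column
$(1+xy,y)$. It determines $y$, it determines $x$ up to $\gcd(y,N)$ choices, and
then it determines $z$. For the terms in question
$\gcd(y,N)\leq p^{e-1}\leq r^{1/3}$. So $|h(g)|\leq r^{1/3}N^{-3}$, and also
$\sum_g|h(g)|\leq1$. By the Plancherel formula and $|K|\leq N^3$,
\[
\dim\rho\cdot\|\rho(h)\|^2\leq|K|\sum_g|h(g)|^2\leq r^{1/3}.
\]
Thus $\|\rho(h)\|\leq\sqrt8\,r^{-1/3}$, and $1+\sqrt8<4$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem:Neben}]
Regard $\rho$ as a representation of $\prod_pSL_2(\Z_p)$, and write
$\psi=\prod_p\psi_p$. For a primitive vector $(a,c)\in\Z_p^2$ define $[a,c]_p$ as
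before, using $\gamma\in SL_2(\Z_p)$. Operators belonging to different primes
commute, and $[a,c]=\prod_p[a,c]_p$, where almost all factors are the identity.
On $E^\psi$ we have
\[
[a+xc,c]_p=[a,c]_p,\qquad[ua,uc]_p=\psi_p(u)[a,c]_p
\qquad(x\in\Z_p,\ u\in\Z_p^*).
\]
Put
\[
A_p=[0,1]_p,\qquad B_2=[1,2]_2,\qquad B_3=[1,3]_3+[-1,3]_3 .
\]
If $c$ is a unit, then $[a,c]_p=\psi_p(c)A_p$ on $E^\psi$. With
$\psi^{(p)}=\prod_{p'\neq p}\psi_{p'}$ we therefore have on $E^\psi$
\begin{equation}\label{Eq:MM}
M=\bigl(4A_2+\psi^{(2)}(2)B_2\bigr)\prod_{p\neq2}A_p,\qquad
M'=\bigl(\psi^{(3)}(3)B_3-2A_3\bigr)\prod_{p\neq3}A_p .
\end{equation}
For $u\in\Z_p^*$ we have
$H_u[a,c]_p=[ua,u^{-1}c]_p=\psi_p(u)^{-1}[u^2a,c]_p$. For the vectors occurring
in $A_p$ and $B_p$ we have $u^2a\equiv a$ modulo $c$. So these operators invert
$\psi_p$ and preserve the other components of $\psi$. This proves the first
assertion.

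\smallskip
\textit{Local relations.} Let $z_p$ be the image of $-1\in SL_2(\Z_p)$. Inverting
the matrices gives $A_p^*=z_pA_p$ and $B_p^*=z_pB_p$. Integrals below are taken
over $\Z_p$, with total mass 1. If $p\mid c$, then on $E^\psi$
\begin{equation}\label{Eq:Hecke}
A_p[a,c]_p=\int[-c,a+xc]_p\,dx=\Bigl(\int\psi_p(a+xc)\,dx\Bigr)A_p .
\end{equation}
For $p=2,3$ it follows that $A_pB_p=(p-1)A_p$ if $\psi_p=1$, and $A_pB_p=0$
otherwise. Taking adjoints gives the same formulas for $B_pA_p$. Thus $B_p$
commutes with $A_p$, and on the image of $A_p$ it is the scalar $p-1$ or $0$
respectively.

Next let $Q_p=A_p^*A_p=\int[1,y]_p\,dy$. We compute $A_pQ_p$ by using
(\ref{Eq:Hecke}) for $p\mid y$, and $[1,y]_p=\psi_p(y)A_p$ for units $y$. If
$\psi_p$ has conductor $p^e>1$, we get $A_pQ_p=p^{-e}A_p$, so the eigenvalues of
$Q_p$ lie in $\{0,p^{-e}\}$. If $\psi_p=1$, then $A_p$ is self-adjoint and
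\[
A_p^3=p^{-1}A_p+(1-p^{-1})A_p^2 .
\]
In this case the eigenvalues of $A_p$ lie in $\{0,1,-1/p\}$, and those of $Q_p$
in $\{0,1,p^{-2}\}$. A vector with $Q_pf=f$ is fixed by both unipotent subgroups,
hence by $SL_2(\Z_p)$.

The $Q_p$ commute with each other and with $M$ and $M'$. So it is enough to prove
the inequality on each joint eigenspace of the $Q_p$ in $E^\psi+E^{\bar\psi}$.
Let $q_p$ be the eigenvalues, and put $q'=\prod_{p\neq2}q_p$. If $q'\neq0$, then
$1/q'$ is an odd integer divisible by the odd part of the conductor of $\psi$.

\smallskip
\textit{The case $q_2=0$.} By (\ref{Eq:MM}), $\|Mf\|\leq\sqrt{q'}\|f\|$. If
$q'\neq1$, then $q'\leq\frac13$ and we are done. If $q'=1$, then $\psi=\psi_2$
and $Mf=B_2f$, so that
\[
\|f+\rho(\ell^2)f\|^2=2\,\mathrm{Re}\langle f+Mf,f\rangle\leq2\|(1+M)f\|\,\|f\|.
\]
The matrix $\ell^4t^{-1/5}\ell^{-20}\in SL_2(\Z_2)$ has first column $(5,0)$, so
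it acts on $f$ as $H_5$. Since $t^{-1/5}$ fixes $f$, the triangle inequality
gives $\|H_5f-f\|\leq12\|f+\rho(\ell^2)f\|$. The group $\Z_2^*$ is topologically
generated by $5$ and $-1$, so $\psi(5)\neq1$. As $\psi$ has order at most 6, we
have $\|H_5f-f\|\geq\|f\|$. Hence $\|(1+M)f\|\geq\|f\|/288$.

\smallskip
\textit{The case $q_2\neq0$.} Now $B_2$ is a scalar, and (\ref{Eq:MM}) gives
$\|Mf\|^2=\mu\|f\|^2$ with
\[
\mu=\begin{cases}
16q_2q'&\mbox{if }\psi_2\neq1,\\
|4+\psi(2)|^2q'&\mbox{if }\psi_2=1,\ A_2=1,\\
|2-\psi(2)|^2q'&\mbox{if }\psi_2=1,\ A_2=-\frac12 .
\end{cases}
\]
Here $\psi$ is viewed as a primitive Dirichlet character. Its order is at most 6,
so the possible values of $\mu$ accumulate only at $0$. Since
$\|(1+M)f\|\geq|1-\sqrt\mu|\,\|f\|$, we are done unless $\mu=1$.

Let $\mu=1$. Then all $q_p$ are non-zero, and there are only finitely many
possibilities for them. Moreover the conductor of $\psi$ is either 16, or odd and
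at most 25. The operator $B_3$ is now a scalar too. By (\ref{Eq:MM}),
$\|M'f\|^2=\mu'\|f\|^2$ with $\mu'$ in a finite set, and $\mu'=0$ only if
$\psi_3=1$, $A_3=1$ and $\psi(3)=1$. It remains to exclude this. The conductor
would be one of
\[
5,\ 7,\ 11,\ 13,\ 16,\ 17,\ 19,\ 23,\ 25 .
\]
Modulo each of these except 13, the units are generated by $3$ and $-1$, on which
$\psi$ is trivial. Modulo 13 these two elements generate the squares. So $\psi$
is the quadratic character modulo 13, and $\psi(2)=-1$. Then $\mu=9q'$, where
$1/q'$ is divisible by 13. This contradicts $\mu=1$.
\end{proof}

\end{document}
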